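# Mixings of inhomogeneous continuum random trees: a de Finetti theorem and the limits of uniform spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the mixings of inhomogeneous continuum random trees by one symmetry: the end of a path between two leaves can be cut off and glued back the other way round without changing the law. We then show that the uniform spanning tree of any finite network acquires this symmetry as soon as its branches are much longer than the mixing time. All its non-degenerate scaling limits are therefore such mixings. If its branch points are also far apart compared with the mixing time, it converges to the Brownian continuum random tree. No transitivity, regularity or transience is assumed.

## 1 Introduction

### 1.1 Background

Inhomogeneous continuum random trees (ICRTs) were introduced by Camarri and Pitman [8] and by Aldous and Pitman [3, 4]. They extend the Brownian continuum random tree [1] by allowing branch points of infinite degree, called hubs. Aldous, Miermont and Pitman [2] compared them to the extremal processes in Kallenberg's theorem on exchangeable increments [13], and predicted that Lévy trees are mixings of ICRTs. Wang [19] proved this for stable trees and identified the mixing law. Blanc-Renaudie [7] obtained it for the Lévy trees that are limits of Bienaymé trees.

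Kallenberg's theorem does more than decompose Lévy bridges: it describes *all* the mixings by a symmetry. For trees, this raises two questions.

- **Characterisation.** Which symmetry singles out the mixings of ICRTs among all random trees?
- **Universality.** The convergence theorems of [7, 8] rest on exact bijections. Do the same limits govern models that have no such structure?

We answer the first question in full. We then use the answer to treat the second one for uniform spanning trees.

For these trees, Peres and Revelle [17] proved convergence to the Brownian tree on vertex-transitive graphs that mix fast and satisfy a transience condition. This includes tori of dimension at least five, and Schweinsberg [18] treated dimension four. Archer, Nachmias and Shalev [5] strengthened the topology in high dimensions, and Archer and Shalev [6] treated dense graphs. Michaeli, Nachmias and Shalev [16] found the order of the diameter without transitivity, for nearly regular graphs. These works split a random walk into almost independent pieces and estimate their lengths and capacities. We instead prove an approximate symmetry, which lets us work on arbitrary networks, including those whose limits have hubs.

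The characterisation is stated in Section 1.2 and the results on spanning trees in Section 1.3. Section 1.4 describes the steps of the proofs.

### 1.2 The line-breaking algorithm and the flip

A *tree array* is a pseudo-metric $D=(D_{ij})_{i,j\ge0}$ whose finite restrictions embed isometrically in trees. It is *proper* if $D_{ij}+D_{ik}>D_{jk}$ for all distinct $i,j,k$. In that case $0,\dots,k$ are the leaves of a unique tree $R_k$ with positive edge lengths and no vertex of degree 2. The *shape* of $R_k$ is the underlying leaf-labelled graph.

The distances between i.i.d. points of a random measured real tree form an exchangeable tree array. Convergence in law of these arrays, in the product topology, is equivalent to convergence in law of the trees for the Gromov–Prokhorov topology [11].

Let $\Theta$ be the set of sequences $\theta=(\theta_0,\theta_1,\dots)$ with $\theta_0\ge0$, $\theta_1\ge\theta_2\ge\dots\ge0$ and $0<\|\theta\|^2=\sum_{i\ge0}\theta_i^2<\infty$.

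**Line-breaking algorithm** [4, 8]. For each $i\ge1$, place a Poisson process of rate $\theta_i$ on $(0,\infty)$ and give its points the colour $i$. Independently, take a Poisson process of intensity $\theta_0^2$ on $\{0<v<u\}$, and give each pair $v,u$ a colour of its own. A point that is not the first of its colour is a *cutpoint*. Let $\eta_1<\eta_2<\cdots$ be the cutpoints. Start from $[0,\eta_1]$, and for each $j\ge 1$ glue the left end of $[\eta_j,\eta_{j+1}]$ to the first point with the colour of $\eta_j$. Leaf $0$ is the origin, and leaf $j$ is the right end of the $j$-th segment.

We write $\mathbf P^\theta$ for the law of the resulting proper array. If $\theta_0>0$ or $\sum\theta_i=\infty$, this is the array of i.i.d. points of the $\theta$-ICRT [4]. The Brownian tree corresponds to $\theta=(1,0,0,\dots)$. A *mixing of ICRTs* is a law $\int\mathbf P^\theta\,\Lambda(d\theta)$, where $\Lambda$ is a probability measure on $\Theta$.

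**The flip.** Fix $x>0$. Cut the path from leaf $0$ to leaf $1$ at distance $x$ from leaf $0$. Turn the detached part round, glue it back by its leaf $1$, and give the label $1$ to its freed end. If $x\ge D_{01}$, do nothing.

In formulas, for $j\ge 2$ let $h_j=\frac12(D_{01}+D_{0j}-D_{1j})$ be the position at which $j$ branches off the path. Put $h_j'=h_j$ if $h_j\le x$, and $h_j'=x+D_{01}-h_j$ otherwise. The flipped array $D'=\Psi_xD$ has $D'_{01}=D_{01}$ and, for $j,l\ge2$,

$$D'_{0j}=D_{0j}+h_j'-h_j,\quad D'_{1j}=D_{1j}-h_j'+h_j,\quad D'_{jl}=D_{jl}+|h'_j-h'_l|-|h_j-h_l|.$$

The map $(x,D)\mapsto\Psi_xD$ is continuous wherever $x\notin\{h_2,h_3,\dots\}$. A random array is *flip-invariant* if $\Psi_xD$ has the law of $D$ for almost every $x$.

**Theorem 1.1.** *A random proper tree array is exchangeable and flip-invariant if and only if its law is a mixing of ICRTs. The mixing measure is unique.*

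For example, the density of $R_k$ for a stable tree depends only on the degrees and the total length [9, Theorem 3.3.3]. Stable trees are thus flip-invariant, and we recover the existence of the mixing in [19].

### 1.3 Uniform spanning trees and the main results

Let $G$ be a finite connected graph with positive conductances, loops being allowed. Let $P$ be the transition matrix of the random walk on $G$ and $\pi$ its stationary law. We assume that the eigenvalues of $P$ are non-negative. Making the walk lazy ensures this, and changes neither $\pi$ nor the tree below. The *mixing time* is

$$r=\min\{t\ge1:\ |P^t(x,y)/\pi(y)-1|\le \tfrac12\text{ for all }x,y\}.$$

The uniform spanning tree $\mathcal T$ is chosen with probability proportional to the product of its conductances. Write $d$ for its graph distance and $[x,y]$ for its paths. Let $X_0,X_1,\dots$ be i.i.d. with law $\pi$, independent of $\mathcal T$. Let $\iota$ be the length of the central edge of the tree spanned by $X_0,\dots,X_3$, that is, the distance from the branch point of $X_0,X_1,X_2$ to the projection of $X_3$ on the tree they span.

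Now take a sequence of networks $G_n$, and put $D^n=(d(X_i,X_j))_{i,j\ge0}$. We usually omit the index $n$. Our hypotheses are:

- **(H1)** $d(X_1,[X_0,X_2])/r\to\infty$ in probability.
- **(H2)** $\iota/r\to\infty$ in probability.

**Theorem 1.2.** *Assume (H1). Let $(a_n)$ be any positive sequence, and let $D$ be a subsequential limit in law of $D^n/a_n$, with entries in $[0,\infty]$. Then the law of $D$ is a convex combination of*

*(i) the point mass at the zero array;*

*(ii) the point mass at the array whose off-diagonal entries are infinite;*

*(iii) a mixing of ICRTs.*

*If $a_n=\min\{y:\mathbb P(d(X_0,X_1)\le y)\ge\frac14\}$, then (i) has weight $0$ and (iii) has weight at least $\frac14$.*

In particular, every Gromov–Prokhorov limit of $(\mathcal T,d/a_n,\pi)$ that is almost surely not a single point is a mixing of ICRTs.

**Theorem 1.3.** *Assume (H1) and (H2). Then, for a suitable deterministic sequence $(a_n)$, the trees $(\mathcal T,d/a_n,\pi)$ converge in law to the Brownian continuum random tree for the Gromov–Prokhorov topology.*

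The hypotheses are weak enough to hold on the four-dimensional torus of side $N$. There, by [18], distances exceed the mixing time only by a factor of order $(\log N)^{1/6}$. They also follow from conditions that do not mention the tree. Write $\pi^*=\max\pi$ and $\pi_*=\min\pi$.

**Proposition 1.4.** *If $r^5\pi^*\to0$, then (H1) holds. If $r^7(\pi^*)^3/\pi_*^2\to0$, then (H1) and (H2) hold.*

**Corollary 1.5.** *On any sequence of regular graphs with $n$ vertices and $r=o(n^{1/7})$, the rescaled uniform spanning tree converges to the Brownian continuum random tree.*

This includes all regular expanders. To our knowledge, convergence was not known for general non-transitive expanders of bounded degree. The first condition of Proposition 1.4 holds for every expander network with $n^{-C}\le\pi_*\le\pi^*\le n^{-c}$, however uneven its degrees are.

**Remarks.**

(a) Every $\mathbf P^\theta$ occurs in Theorem 1.2. With conductances $p_xp_y$, where $p$ is a probability vector, we have $r=1$, and $\mathcal T$ is the $p$-tree of [8].

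(b) Non-trivial mixings occur too. Take $p_1=p_2=n^{-1/2}$ and the other $p_x$ equal. Add an edge between $1$ and $2$ whose conductance is the effective conductance between them. The lazy walk has $r=O(\log n)$, and the new edge belongs to $\mathcal T$ with probability $\frac12$. Deleting or contracting it gives a $p$-tree. So $D^n/\sqrt n$ converges to $\frac12\mathbf P^{(1,1,1,0,\dots)}+\frac12\mathbf P^{(1,2,0,\dots)}$.

(c) Under (H1) alone, we do not prove that (ii) can be removed by a good choice of $a_n$. We also make no claim about the Gromov–Hausdorff topology.

### 1.4 Outline of the proof

Let $\mathbf d=(d_1\ge\dots\ge d_m\ge2)$ be integers and let $L>0$. Denote by $\mathbf U^{\mathbf d,L}$ the law of the following tree. Its shape is uniform among the leaf-labelled shapes whose branch points have degrees $d_1+1,\dots,d_m+1$. Its edge lengths are independent of the shape and uniform on the simplex of total length $L$.

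As in [19], we study a tree through its finite spanning subtrees. The main step towards Theorem 1.1 is the following result.

**Proposition 1.6.** *Let $D$ be proper, exchangeable and flip-invariant, and let $k\ge2$. Conditionally on its degrees and its total length, $R_k$ has law $\mathbf U^{\mathbf d,L}$.*

The law $\mathbf U^{\mathbf d,L}$ has a line-breaking description, so we can let $k\to\infty$. This is done in Section 2. For $p$-trees, the symmetry of the vertices along a path goes back to Joyal's bijection [12], and for ICRTs it is visible in the formulas of [3]. What is new in Theorem 1.1 is that the symmetry is sufficient.

Section 3 shows that spanning trees are approximately flip-invariant. Condition on an initial segment of $[X_0,X_1]$. By Wilson's algorithm [20], the rest of the path is the loop erasure of a walk conditioned to hit that segment at its tip. We remove the last few mixing times of this walk. This changes its loop erasure very little, and the remaining walk has an almost reversible law. An exact identity, Lemma 3.3, shows that the errors are small for most positions of the cut.

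In Section 4 we deduce Theorem 1.2. We then use negative correlations to show that, without hubs, the scale of the limit is deterministic. Proposition 1.4 is proved in Section 5. Two computations are left to the appendices.

## 2 Flip-invariant trees

### 2.1 Trees with finitely many leaves

*Proof of Proposition 1.6.*

**Step 1: positions on a path.** Put $\varrho=D_{01}$. Each branch point of $R_k$ on the path from $0$ to $1$ carries a *bush*, made of all the subtrees hanging there, with their labels and lengths. Number the bushes according to their least labels. Let $z_1,\dots,z_p\in(0,\varrho)$ be their positions, which are distinct.

The flip at $x$ preserves $\varrho$ and the bushes, and acts on the positions by reversing $(x,\varrho)$. By Fubini's theorem, for almost every value of $\varrho$ and of the bushes, the conditional law $\nu$ of $z$ is invariant under this reversal for almost every $x$. The successive flips at $a$, $a+\varrho-b$ and $a$ reverse $(a,b)$ and fix its complement. So $\nu$ is invariant under the reversal of almost every interval.

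Fix a vector with distinct coordinates, and two intervals containing its $j$-th coordinate and no other. Near this vector, the composition of the two reversals is a translation of the $j$-th coordinate. Hence $\nu$ is locally translation invariant, and has a constant density on each of the $p!$ sets where the order of the coordinates is fixed. Reversing an interval that contains exactly two coordinates shows that these constants agree.

Thus, given $\varrho$ and the bushes, the positions are i.i.d. uniform. By exchangeability, the same holds on the path between any two leaves.

**Step 2: edge lengths.** For a shape $t$, let $\nu_t$ be the law of the edge lengths restricted to the event that the shape is $t$. It is a measure on an open orthant. Any two edges $e,f$ lie on a common path between two leaves. So Step 1 gives $(\partial_e-\partial_f)\nu_t=0$ in the sense of distributions.

The level sets of the total length are convex. Therefore $\nu_t$ is a mixture of the uniform laws on these level sets. Its mixing measure is $m_t(dL)=\mathbb P(\text{shape}=t,\ \text{total length}\in dL)$.

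**Step 3: shapes.** It remains to show that $m_t$ depends only on the degrees of $t$. By Step 1, $m_t$ is unchanged when the bushes along a path are permuted.

In particular, we may exchange two subtrees hanging from distinct vertices $u,v$ and pointing away from the path between $u$ and $v$. To do so, pick a leaf in each subtree, and reverse the order of the bushes from $u$ to $v$ on the path between these leaves.

Take a path of $t$ with the greatest number of edges. Suppose that a subtree other than a single leaf hangs from one of its vertices $u$. Then some end leaf of the path is attached to a vertex other than $u$. Exchanging this leaf with the subtree creates a longer path. After finitely many exchanges we reach a caterpillar, that is, a shape whose branch points all lie on one path.

Two caterpillars with the same degrees differ by a permutation of the bushes and a permutation of the leaf labels. Neither changes $m_t$. ∎

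**Lemma 2.1.** *For each $i\le m$, place $d_i$ independent uniform points of colour $i$ in $(0,L)$. Apply the line-breaking rule to $[0,L]$, with the last leaf at $L$. The resulting tree has law $\mathbf U^{\mathbf d,L}$.*

*Proof.* Read from left to right, the colours form a uniform word in which $i$ appears $d_i$ times. Line-breaking maps these words bijectively to the shapes with labelled branch points in which $i$ has degree $d_i+1$. This is the Foata–Fuchs bijection [10], used for ICRTs in [7]. Its inverse lists the branch points from leaf $0$ to leaf $1$, then those from the subtree already spanned to leaf $2$, starting at the point of attachment, and so on.

Forgetting the labels of the branch points is a constant-to-one map, so the shape is uniform. The edge lengths are the spacings of the points. These are uniform on the simplex and independent of the word. ∎

Put $\sigma^2=L^{-2}\sum_id_i(d_i-1)$, and $d_i=0$ for $i>m$. The next lemma is proved in Appendix A. Its second part is a version of the birthday limit theorem of [8]; see also [7].

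**Lemma 2.2.**

*(i) Under $\mathbf U^{\mathbf d,L}$, for all $t>0$,*

$$\mathbb P(D_{01}\le t)\le\frac{\sigma^2t^2}2,\qquad \mathbb P(D_{01}>t)\le\Big(1+\frac{\sigma^2t^2}{2+2\sigma t}\Big)^{-1}.$$

*(ii) Suppose that $L\to\infty$, that $\sigma$ has a limit in $(0,\infty)$, and that $d_i/L\to\theta_i$ for each $i\ge1$. Define $\theta_0\ge0$ by $\|\theta\|=\lim\sigma$. Then the distances between the leaves converge in law to $\mathbf P^\theta$.*

*(iii) Under $\mathbf P^\theta$, the parameters of $R_k$ satisfy $\sigma\to\|\theta\|$ and $d_i/L\to\theta_i$ almost surely as $k\to\infty$.*

### 2.2 Proof of Theorem 1.1

Suppose that $D$ is proper, exchangeable and flip-invariant. Let $\mathbf d^k,L_k,\sigma_k$ be the parameters of $R_k$. Since $0<D_{01}<\infty$, Proposition 1.6 and Lemma 2.2(i) show that $(\sigma_k)$ is tight in $(0,\infty)$.

We have $L_k^2\sigma_k^2\ge2\sum_i(d_i^k-1)=2(k-1)$, so $L_k\to\infty$ in probability. Also $d_i^k/L_k\le\sqrt2\,\sigma_k$. Hence $(\sigma_k,(d_i^k/L_k)_{i\ge1})$ converges in law along a subsequence. Skorokhod's representation theorem and Lemma 2.2(ii) now show that the law of $D$ is a mixing of ICRTs. The mixing measure is unique because $\theta$ is a function of $D$, by Lemma 2.2(iii).

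Conversely, $\mathbf U^{\mathbf d,L}$ is exchangeable. Under this law, the positions in Step 1 are conditionally i.i.d. uniform, so every flip preserves it.

Each $\mathbf P^\theta$ is a limit of such laws. Indeed, let $\mathbf d$ consist of those numbers $\lfloor\theta_iL\rfloor$, $i\ge1$, that are at least $2$, together with $\lfloor\theta_0^2L^2/2\rfloor$ entries equal to $2$, and let $L\to\infty$. Exchangeability passes to the limit. So does invariance under $\Psi_x$, unless $x$ is an atom of the law of $h_2$. Both properties are preserved by mixing. ∎

## 3 Reversing a loop-erased walk

### 3.1 Some facts about random walks

Let $Z$ be the random walk on $G$. For a non-empty vertex set $A$, let $T_A$ and $T_A^+$ be its first visits to $A$ at times $\ge0$ and $\ge1$. Put

$$\tau(A)=\mathbb E_\pi T_A,\qquad M(A)=\max_x\mathbb E_xT_A,\qquad e_A(u)=\mathbb E_uT_A^+,\qquad H_A(u)=\mathbb P_\pi(Z_{T_A}=u).$$

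The uniform distance to equilibrium is submultiplicative, so

$$|P^t(x,y)/\pi(y)-1|\le2^{-\lfloor t/r\rfloor},\qquad t\ge r.\tag{3.1}$$

Time reversal gives, for $u\in A$,

$$\mathbb P_\pi(T_A=t,\ Z_t=u)=\pi(u)\,\mathbb P_u(T_A^+>t),\qquad H_A(u)=\pi(u)\,e_A(u).\tag{3.2}$$

From any starting point, the walk hits $A$ within $r+t$ steps with probability at least $\frac12\mathbb P_\pi(T_A\le t)$. Hence

$$M(A)\,\mathbb P_\pi(T_A\le t)\le2(r+t).\tag{3.3}$$

We use the standard description of loop erasure [14, Chapter 9]. The *weight* of a path is the product of its transition probabilities. Let $\beta=(\beta_0,\dots,\beta_q)$ be a self-avoiding path outside $A$. The paths outside $A$ with loop erasure $\beta$ have total weight

$$\prod_{j=1}^qP(\beta_{j-1},\beta_j)\ \prod_{j=0}^qg_{A\cup\{\beta_0,\dots,\beta_{j-1}\}}(\beta_j,\beta_j),\tag{3.4}$$

where $g_B$ is the Green function of the walk killed on $B$. The second product does not depend on the order of the vertices. Given the loop erasure, the loops erased at the different vertices are independent. The loop at $\beta_j$ consists of a geometric number of independent excursions avoiding $A\cup\{\beta_0,\dots,\beta_{j-1}\}$.

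We also use Wilson's algorithm [20; 15, Chapter 4]. Conditionally on $\mathcal T$ containing a given subtree, the path from a vertex to that subtree is the loop erasure of a walk stopped on hitting it.

Throughout this section, $m\ge1$ is an integer, and

$$\varepsilon=2^{-m},\qquad s=(m+1)r.$$

### 3.2 Forgetting the endpoint

For $u\in A$, let $\mathbf Q_{A,u}$ be the law of $Z[0,T_A]$ under $\mathbb P_\pi(\,\cdot\mid Z_{T_A}=u)$. Let $\mathbf M_A$ be the probability measure on finite paths $\omega$ outside $A$ given by

$$\mathbf M_A(\omega)=\pi(\omega_0)\,\mathrm{weight}(\omega)/\tau(A).$$

By (3.4) and the reversibility of $P$, the law of the loop erasure under $\mathbf M_A$ is invariant under reversal.

**Lemma 3.1.** *One can couple $Z\sim\mathbf Q_{A,u}$ and $\omega\sim\mathbf M_A$ so that $T_A\ge s$ and $Z[0,T_A-s]=\omega$, except with probability at most $2\varepsilon+4s/e_A(u)$.*

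*Proof.* Write $e=e_A(u)$ and $b=\mathbb P_u(T_A^+>r)$. Define

$$k(x)=\mathbb P_u(Z_s=x,\ T_A^+>s),\qquad \tilde k(x)=\mathbb P_u(Z_s=x,\ T_A^+>r).$$

Reverse the last $s$ steps and use (3.2). We find that the law of $Z[0,T_A-s]$ on $\{T_A\ge s\}$ has density $\tau(A)k(x)/(\pi(x)e)$ with respect to $\mathbf M_A$, where $x$ is the endpoint of the path.

By (3.1),

$$k\le\tilde k\le(1+\varepsilon)b\pi,\qquad \tilde k\ge(1-\varepsilon)b\pi,\qquad \sum_x(\tilde k-k)(x)\le\tfrac32\,\mathbb P_\pi(T_A\le s-r).$$

Together with (3.3), this yields

$$e\ge\sum_xk(x)\,\mathbb E_xT_A\ge(1-\varepsilon)\,b\,\tau(A)-3s.$$

The density is therefore at most $K=\frac{1+\varepsilon}{1-\varepsilon}(1+3s/e)$. By (3.2), the event $\{T_A\ge s\}$ has probability at least $1-s/e$. So the two laws have common mass at least $(1-s/e)/K\ge1-2\varepsilon-4s/e$. ∎

The following estimate is proved in Appendix B.

**Lemma 3.2.** *Condition on the loop erasure $\rho$ of $Z[0,T_A]$. Put $B=A\cup\rho$, and let $W$ be the set of the last $s$ vertices of $\rho$ outside $A$, or all of them if there are fewer. The probability that some loop erased at a vertex of $W$ contains an excursion of more than $s$ steps is at most*

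$$2\varepsilon+2H_B(W)+s/\tau(B).$$

Suppose that $T_A\ge s$ and that there is no such excursion. Let $\beta$ be the loop erasure of $Z[0,T_A-s]$. We claim that

$$\rho\text{ and }\beta\text{ coincide after deleting at most }s\text{ final vertices from each.}\tag{3.5}$$

Indeed, let $y$ be the first vertex of $\beta$ visited by $Z[T_A-s,T_A]$. The two paths agree up to $y$. The path $\rho$ has at most $s$ further vertices, so $y\in W$. If $\beta$ had more than $s$ further vertices, the excursion from $y$ straddling time $T_A-s$ would have more than $s$ steps.

### 3.3 Flips in the spanning tree

Let $A_0$ be either $\{X_0\}$ or the path $[X_0,X_2]$. Let $\gamma=(\gamma_0,\dots,\gamma_N)$ be the path of $\mathcal T$ from $A_0$ to $X_1$. Put $A_i=A_0\cup\gamma[0,i]$ and $B=A_N$.

**Lemma 3.3.** *Given $A_0$, $N\ge i$ and $\gamma[0,i]$, the path from $X_1$ to $\gamma_i$ is the loop erasure of a walk with law $\mathbf Q_{A_i,\gamma_i}$. Moreover,*

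$$\sum_{i\ge1}\mathbb E\Big[\frac{\mathbf 1_{\{N\ge i\}}}{e_{A_i}(\gamma_i)}\Big]\le1.\tag{3.6}$$

*Proof.* Condition on $A_0$. Let $\xi$ be a possible value of $\gamma[0,i]$, with tip $u$. Let $p(\xi)$ be the probability that the path of $\mathcal T$ from $A_0$ to $u$ is $\xi$. Run Wilson's algorithm first from $u$ and then from $X_1$. This proves the first assertion. With (3.2), it also gives

$$\mathbb P(\gamma\text{ begins with }\xi)=p(\xi)H_{A_0\cup\xi}(u)=p(\xi)\,\pi(u)\,e_{A_0\cup\xi}(u)=\mathbb P(\gamma=\xi)\,e_{A_0\cup\xi}(u).$$

Divide by $e_{A_0\cup\xi}(u)$ and sum over $\xi$. ∎

From now on we assume (H1). We let $m=m_n$ tend to infinity so slowly that

$$d(X_1,[X_0,X_2])/s\to\infty\quad\text{in probability.}\tag{3.7}$$

**Proposition 3.4.** *Fix $k\ge3$. For each $i\ge1$, the tree spanned by $X_0,\dots,X_k$ can be coupled with a copy of it, marked with hats, so that the following hold outside an event of probability $\delta_i$.*

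*(a) If $N<i$, the two trees are equal. Otherwise they have the same $A_0$ and the same $\gamma[0,i]$, and $|\hat N-N|\le2s$.*

*(b) The other points $X_j$ are joined to $B$ and to $\hat B$ by the same subtrees. A subtree attached at $\gamma_h$ with $h>i$ is attached in the copy at $\hat\gamma_{\hat h}$, where $|\hat h-(i+N-h)|\le2s$. The other subtrees keep their points of attachment.*

*For any intervals $J_n$ of positive integers with $|J_n|/s\to\infty$, we have $|J_n|^{-1}\sum_{i\in J_n}\delta_i\to0$.*

*Proof.* On $\{N\ge i\}$, condition on $A_0$ and $\gamma[0,i]$. Put

$$W_i=\{\gamma_h:\ i<h\le (i+s)\wedge N\},$$

and let $W_{\rm end}$ be the set of the last $s$ vertices of $\gamma$.

Lemmas 3.1–3.3 couple the remainder $\rho$ of $\gamma$, read from $X_1$, with the loop erasure $\beta$ of a path of law $\mathbf M_{A_i}$. In this coupling, (3.5) holds except on an event of probability at most

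$$\delta_i'=4\varepsilon+4s\,\mathbb E\Big[\frac{\mathbf 1_{\{N\ge i\}}}{e_{A_i}(\gamma_i)}\Big]+2\,\mathbb EH_B(W_i)+\mathbb E\big[1\wedge s/\tau(B)\big].$$

The reversal of $\beta$ has the same conditional law as $\beta$. So we may couple it in the same way with a second remainder $\hat\rho$, which defines $\hat\gamma$. Outside an event of probability $2\delta'_i$, there is then a path $\zeta$, possibly empty, with the following properties:

- After index $i$, the path $\gamma$ consists of at most $s$ vertices, then $\zeta$, then at most $s$ vertices.
- The same is true of $\hat\gamma$, with $\zeta$ reversed.

This gives (a).

Complete both trees by Wilson's algorithm, using the same walks from the remaining points $X_j$. The new branches agree until some walk first hits the union of the two current trees at a vertex of $B\cup\hat B$ outside $A_i\cup\zeta$. If this happens, then in one of the two trees the projection of some $X_j$ on $B$ (respectively $\hat B$) belongs to $W_i\cup W_{\rm end}$ (respectively its hatted version). Given $B$, each projection has law $H_B$. Hence (a) and (b) hold with

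$$\delta_i\le2\delta_i'+2k\,\mathbb EH_B(W_i)+2k\,\mathbb EH_B(W_{\rm end}).$$

We now average over $i\in J_n$. By (3.6) and the bound $\sum_iH_B(W_i)\le s$, the terms depending on $i$ contribute $O(s/|J_n|)$.

Let $X'$ be a further independent point with law $\pi$. Then

$$\mathbb EH_B(W_{\rm end})\le\mathbb P\big(d(X_1,[X_0,X'])\le s\big)\to0.$$

Finally, a loop erasure is no longer than the walk, so $\mathbb P(d(X',B)\le2\tau(B)\mid B)\ge\frac12$. The set $B$ is a union of at most three paths between sampled points. Therefore (3.7) implies that $\tau(B)/s\to\infty$ in probability. ∎

## 4 Proof of the main theorems

**Lemma 4.1.** *If $c_n/s\to\infty$ and $0<\delta<\frac14$, then*

$$\limsup_n\mathbb P\big(d(X_1,[X_0,X_2])\le\delta c_n,\ d(X_0,X_1)\ge c_n\big)\le4\delta.$$

*Proof.* Apply Proposition 3.4 with $A_0=\{X_0\}$ and $J_n=[c_n/4,c_n/2]\cap\mathbb Z$. On the event in question, $X_2$ branches off $\gamma$ at an index $h\ge N-\delta c_n>i$. If the coupling succeeds, then $\hat h\in[i-2s,\ i+\delta c_n+2s]$.

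The law of $\hat h$ does not depend on $i$. So the average over $i\in J_n$ of the probability of this last event is at most $(\delta c_n+4s+1)/|J_n|$, which tends to $4\delta$. ∎

We also need the negative correlation of spanning trees [15, Chapter 4]. For disjoint edge sets $\alpha,\alpha'$,

$$\mathbb P(\alpha\cup\alpha'\subset\mathcal T)\le\mathbb P(\alpha\subset\mathcal T)\,\mathbb P(\alpha'\subset\mathcal T).$$

Summing over pairs of paths of length at most $y$, we obtain

$$\mathbb P\big(D^n_{01}\le y,\ D^n_{23}\le y,\ [X_0,X_1]\text{ and }[X_2,X_3]\text{ are edge-disjoint}\big)\le\mathbb P(D^n_{01}\le y)^2.\tag{4.1}$$

### 4.1 Proof of Theorem 1.2

If $a_n/s$ is bounded along a further subsequence, (3.7) puts us in case (ii). So assume that $a_n/s\to\infty$. The limit $D$ is exchangeable.

**The three cases.** Since $d(X_1,[X_0,X_2])\le D^n_{12}$, Lemma 4.1 with $c_n=ca_n$ gives

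$$\mathbb P(D_{12}<\delta c,\ D_{01}>c)\le4\delta.$$

Letting $\delta\to0$ with $c$ fixed shows that $D_{12}=0$ implies $D_{01}=0$ almost surely. Taking $c=\delta^{-2}$ shows that $D_{12}<\infty$ implies $D_{01}<\infty$.

By exchangeability, the off-diagonal entries are thus all zero, all infinite, or all in $(0,\infty)$. Call the last event $E$. On $E$, the limit is a tree array, and Lemma 4.1 shows that it is proper.

**Flip invariance.** Let $\varphi$ be a compactly supported Lipschitz function of $(D_{jl})_{j,l\le k}$, extended by zero to arrays with infinite entries. Apply Proposition 3.4 with $A_0=\{X_0\}$. When the coupling succeeds, the distances in the copy differ from those in $\Psi_iD^n$ by $O(s)$.

Average over $i\in[x_1a_n,x_2a_n]$, where $0<x_1<x_2$. A flip preserves $D_{01}$ and changes the other entries by at most $D_{01}$. Hence $(x,D)\mapsto\varphi(\Psi_xD)$ is bounded and continuous off the sets $\{x=h_j\}$. Passing to the limit gives

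$$\int_{x_1}^{x_2}\mathbb E\,\varphi(\Psi_xD)\,dx=(x_2-x_1)\,\mathbb E\,\varphi(D).$$

Using a countable determining family of functions $\varphi$, we see that $D$ conditioned on $E$ is flip-invariant, provided $\mathbb P(E)>0$. By Theorem 1.1, its law is a mixing of ICRTs.

**The lower quartile.** Let $a_n$ be as in the last sentence of the theorem. Then

$$\mathbb P(D_{01}<1)\le\tfrac14\le\mathbb P(D_{01}\le1).\tag{4.2}$$

Among the three pairings of four points in a tree, at least one gives edge-disjoint paths. So (4.1) implies

$$\mathbb P\Big(\max_{j,l\le3}D_{jl}<y\Big)\le3\,\mathbb P(D_{01}\le y)^2.$$

Let $y\to0$. The weight $p$ of the zero array satisfies $p\le3p^2$. As $p\le\frac14$, we get $p=0$, and then $\mathbb P(E)\ge\frac14$ by (4.2). ∎

### 4.2 Proof of Theorem 1.3

Let $a_n$ be the lower quartile, and let $D$ be a subsequential limit of $D^n/a_n$. By (H2), we can choose $m_n$ and $c_n$ so that, in addition to (3.7), $c_n/s\to\infty$ and $\iota/c_n\to\infty$ in probability.

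**There are no hubs.** Take $A_0=[X_0,X_2]$. Let $h$ be the distance from $A_0$ to the projection of $X_3$ on $B$. If $h>0$, then $h=\iota$. Thus $\mathbb P(0<h\le3c_n)\to0$.

Apply Proposition 3.4 with $i\in[c_n,2c_n]$. Suppose that $3c_n<h\le\delta a_n$, that $D^n_{01}\ge ca_n$, and that the coupling succeeds. Then, in the copy,

$$d(X_1,[X_0,X_3])=\hat N-\hat h\le\delta a_n+4s,\qquad d(X_0,X_1)\ge ca_n-2s.$$

For $\delta<c/16$, Lemma 4.1 therefore gives

$$\limsup_n\mathbb P(0<h\le\delta a_n,\ D^n_{01}\ge ca_n)\le16\,\delta/c.$$

Use the symmetry between the three binary shapes on four leaves, and let $\delta\to0$ and then $c\to0$. We find that, on $E$, the tree $R_3$ almost surely has a central edge of positive length.

If $\theta_1>0$, then with positive $\mathbf P^\theta$-probability the first two cutpoints have colour $1$, and $R_3$ is a star. So the mixing measure is carried by parameters $(S,0,0,\dots)$. Set $S=0$ on the event that $D$ is infinite.

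**The scale is deterministic.** For the standard Brownian tree, $D_{01}$ has distribution function $f(z)=1-e^{-z^2/2}$. Each of the three shapes of $R_3$ has density $Le^{-L^2/2}$ in its five edge lengths, where $L$ is their sum [1]. Integrate out the central edge. The probability that the paths from $0$ to $1$ and from $2$ to $3$ are disjoint and both shorter than $z$ is

$$g(z)=\int_0^z\!\!\int_0^zuv\,e^{-(u+v)^2/2}\,du\,dv.$$

Note that $g(z)\sim z^4/4$ as $z\to0$. Also $g\ge f^2/4$, because $(u+v)^2/2\le u^2+v^2$.

Disjointness follows from the open condition $D_{01}+D_{23}<D_{02}+D_{13}$. So (4.1) passes to the limit:

$$\mathbb E\,g(Sy)\le\big(\mathbb E f(Sy)\big)^2,\qquad y>0.\tag{4.3}$$

Put $V=f(Sy)$. Then $\mathbb EV^2\le4(\mathbb EV)^2$. The Paley–Zygmund inequality and the bound $V\le S^2y^2/2$ give

$$\mathbb P(S^2\ge y^{-2}\,\mathbb EV)\ge\tfrac1{16}.$$

Hence $y^{-2}\,\mathbb EV$ is bounded, and $\mathbb ES^2<\infty$ by Fatou's lemma.

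Now divide (4.3) by $y^4$ and let $y\to0$. Fatou's lemma on the left and dominated convergence on the right yield

$$\mathbb ES^4\le(\mathbb ES^2)^2.$$

So $S$ is constant. It is positive on $E$, hence $\mathbb P(E)=1$. By (4.2), $f(S)=\frac14$, so the limit does not depend on the subsequence. Replacing $a_n$ by $a_n/S$ gives the standard Brownian tree. ∎

## 5 Sufficient conditions

*Proof of Proposition 1.4.* Put $\kappa=\sqrt{r\pi^*}$, so that $\kappa\ge\pi^*$. Below, $C$ denotes a universal constant.

**Step 1.** We show that

$$\mathbb E\,\pi([X_0,X_1])\le4\kappa.\tag{5.1}$$

If the path has mass at least $\kappa$, let $\xi$ be its shortest initial segment with $\pi(\xi)\ge\kappa$, and let $u$ be the tip of $\xi$. Then $\pi(\xi)\le2\kappa$.

By Lemma 3.3, the rest of the path has at most $T_\xi$ vertices, where the walk has law $\mathbf Q_{\xi,u}$. By (3.2) and the Markov property, the mean of $T_\xi$ under this law is

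$$\frac1{e_\xi(u)}\sum_{t\ge1}\sum_{t'\ge t}\mathbb P_u(T_\xi^+>t')\le M(\xi).$$

By (3.3) with $t=0$, we have $M(\xi)\le2r/\kappa$. So the rest of the path has mean mass at most $2r\pi^*/\kappa=2\kappa$. This proves (5.1).

**Step 2.** We show that, for integers $\ell\ge1$,

$$\mathbb P\big(d(X_1,[X_0,X_2])\le\ell\big)\le C\ell r\kappa.\tag{5.2}$$

Put $A=[X_0,X_2]$, and let $Z$ be an independent stationary walk. By the symmetry in (3.4), erasing the loops of $Z[0,T_A]$ backwards gives the same law as erasing them forwards. The backward erasure starts at $Z_{T_A}$. From a vertex $v$ it moves to $Z_{t(v)-1}$, where $t(v)$ is the time of the first visit to $v$.

Let $t=(\ell+2)r$. Let $\gamma'$ be the backward erasure of the walk between time $t$ and its first visit to $A$ from that time on. By (5.1), $\mathbb E\pi(\gamma')\le4\kappa$. Consider the following three events.

- $T_A\le t$. By (5.1), this has probability at most $Ct\kappa$.
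- $Z[0,t-r]$ meets $\gamma'$. Given $A$ and $Z[t,\infty)$, each $Z_j$ with $j\le t-r$ has law at most $\frac32\pi$. So this has probability at most $Ct\kappa$.
- $Z_j=Z_{j'}$ for some $j,j'\le t$ with $j'-j\ge r$. This has probability at most $Ct^2\pi^*\le Ct^2\kappa^2$.

Suppose that none of them occurs. The backward erasure of $Z[0,T_A]$ follows $\gamma'$ until it reaches a vertex $v$ with $t(v)\le t$. This vertex lies on $\gamma'$, so $t(v)>t-r$. Each further step decreases the time of first visit by at most $r$. There are therefore more than $\ell$ further steps. This proves (5.2), which implies (H1) when $r^2\kappa\to0$, that is, when $r^5\pi^*\to0$.

**Step 3.** Assume that $r^7(\pi^*)^3/\pi_*^2\to0$. Then $r^5\pi^*\to0$ as well. Let $B$ be the tree spanned by $X_0,X_1,X_2$. By (3.2) and (3.3),

$$H_B(u)\le\pi^*(1+M(B))\le3r\pi^*/\pi(B).$$

At most $3Kr+1$ vertices of $B$ lie within distance $Kr$ of its branch point. By (5.2), for fixed $\delta>0$ and large $n$, we have $\pi(B)\ge\pi_*\delta/(r\kappa)$ except with probability $C\delta$. Hence, for $K\ge1$,

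$$\mathbb P(\iota\le Kr)\le C\delta+\frac{CK}{\delta}\cdot\frac{r^3\kappa\,\pi^*}{\pi_*}.$$

The square of the last fraction is $r^7(\pi^*)^3/\pi_*^2$. Letting $n\to\infty$ and then $\delta\to0$ proves (H2). ∎

Corollary 1.5 is the case $\pi^*=\pi_*=1/n$ of Proposition 1.4, combined with Theorem 1.3.

## A Limits of finite line-breaking

*Proof of Lemma 2.2.* We use the description in Lemma 2.1.

(i) The length $D_{01}$ is the first cutpoint. The first bound is a union bound over pairs of points of the same colour.

The second bound is trivial for $t\ge L$. For $t<L$, let $N_i$ be the number of points of colour $i$ in $[0,t]$, and put $u_i=\sqrt{d_i(d_i-1)}\,t/L$. Then $u_i\le\sigma t$ and $\sum u_i^2=\sigma^2t^2$. The binomial formula gives

$$\frac1{\mathbb P(N_i\le1)}\ge1+\frac{\mathbb P(N_i=2)}{\mathbb P(N_i\le1)}\ge1+\frac{u_i^2}{2+2u_i}.$$

Taking the product over $i$ proves the bound.

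(ii) By Fatou's lemma, $\theta_0$ is well defined. Fix $t$. On $[0,t]$, each fixed colour converges in total variation to a Poisson process of rate $\theta_i$. Let $I\to\infty$ so slowly that this convergence holds jointly for the first $I$ colours, and that

$$L^{-2}\sum_{i>I}d_i(d_i-1)\to\theta_0^2.$$

We have $d_{I+1}/L\to0$. The probability that some colour $i>I$ has three points in $[0,t]$ is at most $t^3\sigma^2d_{I+1}/L$, which tends to $0$.

Uniformly in $i>I$, colour $i$ has exactly two points in $[0,t]$ with probability $(1+o(1))\,d_i(d_i-1)t^2/(2L^2)$. These two points are then uniformly distributed. By independence, the pairs converge to a Poisson process of intensity $\theta_0^2$ on $\{0<v<u<t\}$.

Colours with at most one point in $[0,t]$ do not affect the tree built from $[0,t]$. In the limit model, the probability that a colour $i>I$ has two points there tends to $0$. As $t$ is arbitrary, the claim follows.

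(iii) Under $\mathbf P^\theta$, the total length of $R_k$ is $\eta_k$. The $d_i$ are the numbers of points in $[0,\eta_k)$ of the colours that appear at least twice.

Let $N_i(t)$ count the points of colour $i\ge1$ in $[0,t]$. Then $N_i(t)/t\to\theta_i$ almost surely. For each $I\ge0$, the increasing process $\sum_{i>I}N_i(t)(N_i(t)-1)$ has mean $t^2\sum_{i>I}\theta_i^2$ and variance $O(t^3)$. Chebyshev's inequality along $t=j^2$ shows that, divided by $t^2$, it converges almost surely to $\sum_{i>I}\theta_i^2$.

Similarly, the number of two-point colours contained in $[0,t]$, divided by $t^2$, converges to $\theta_0^2/2$. These limits give the convergence of $\sigma$. Taking $I$ large, they also give the convergence of the ranked ratios $d_i/L$. ∎

## B Long excursions

*Proof of Lemma 3.2.* We may assume that $B$ is not the whole vertex set. For a set $F$, let $P_F$ be the restriction of $P$ to the complement of $F$, and let $1-\lambda(F)$ be its largest eigenvalue.

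Consider a vertex $y$ of $\rho$ whose loop must avoid $F$. Let $w$ be the total weight of the excursions from $y$ that avoid $F$, and let $w_s$ be the weight of those with at most $s$ steps. The probability that the loop at $y$ contains no longer excursion is $(1-w)/(1-w_s)$. Moreover,

$$\log\frac{1-w_s}{1-w}=\sum_{j\ge1}\frac{w^j-w_s^j}{j}\le\sum_{t>s}\frac{\operatorname{tr}P_F^t-\operatorname{tr}P_{F\cup\{y\}}^t}{t}.$$

To see the inequality, rotate loops cyclically. The right-hand side is then the total weight of the loops at $y$ that avoid $F$ and have more than $s$ steps, each divided by its number of returns to $y$.

Put $B'=B\setminus W$. The sums telescope over $y\in W$. So the probability that there is no long excursion is at least $e^{-\Sigma}$, where

$$\Sigma=\sum_{t>s}\frac{\operatorname{tr}P_{B'}^t-\operatorname{tr}P_B^t}{t}.$$

All the eigenvalues involved are non-negative. Interlacing and (3.1) give, for $t>s$,

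$$\operatorname{tr}P_{B'}^t\le(1-\lambda(B'))^t+2^{-\lfloor t/r\rfloor},\qquad\operatorname{tr}P_B^t\ge(1-\lambda(B))^t.$$

Therefore $\Sigma\le\log(\lambda(B)/\lambda(B'))+\varepsilon$.

It remains to compare the two eigenvalues. Since $\mathbb P_\pi(T_B>t)\le(1-\lambda(B))^t$, we have $\lambda(B)\le1/\tau(B)$. The spectral radius of $g_{B'}$ is at most its largest row sum, so $\lambda(B')\ge1/M(B')$. Finally, (3.1) and the strong Markov property at $T_B$ give

$$M(B')\le s+(1+\varepsilon)\tau(B')\le s+(1+\varepsilon)\big(\tau(B)+H_B(W)M(B')\big).$$

It follows that

$$\frac{\lambda(B')}{\lambda(B)}\ge\frac{\tau(B)}{M(B')}\ge\frac{1-2H_B(W)}{1+\varepsilon+s/\tau(B)}.$$

Hence $1-e^{-\Sigma}\le2\varepsilon+2H_B(W)+s/\tau(B)$. ∎

## References

[1] D. Aldous. The continuum random tree III. *Ann. Probab.* 21 (1993).

[2] D. Aldous, G. Miermont and J. Pitman. The exploration process of inhomogeneous continuum random trees, and an extension of Jeulin's local time identity. *Probab. Theory Related Fields* 129 (2004).

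[3] D. Aldous and J. Pitman. A family of random trees with random edge lengths. *Random Structures Algorithms* 15 (1999).

[4] D. Aldous and J. Pitman. Inhomogeneous continuum random trees and the entrance boundary of the additive coalescent. *Probab. Theory Related Fields* 118 (2000).

[5] E. Archer, A. Nachmias and M. Shalev. The GHP scaling limit of uniform spanning trees in high dimensions. *Comm. Math. Phys.* 405 (2024).

[6] E. Archer and M. Shalev. The GHP scaling limit of uniform spanning trees of dense graphs. *Random Structures Algorithms* 65 (2024).

[7] A. Blanc-Renaudie. Limit of trees with fixed degree sequence. arXiv:2110.03378.

[8] M. Camarri and J. Pitman. Limit distributions and random trees derived from the birthday problem with unequal probabilities. *Electron. J. Probab.* 5 (2000).

[9] T. Duquesne and J.-F. Le Gall. Random trees, Lévy processes and spatial branching processes. *Astérisque* 281 (2002).

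[10] D. Foata and A. Fuchs. Réarrangements de fonctions et dénombrement. *J. Combinatorial Theory* 8 (1970).

[11] A. Greven, P. Pfaffelhuber and A. Winter. Convergence in distribution of random metric measure spaces (Λ-coalescent measure trees). *Probab. Theory Related Fields* 145 (2009).

[12] A. Joyal. Une théorie combinatoire des séries formelles. *Adv. Math.* 42 (1981).

[13] O. Kallenberg. Canonical representations and convergence criteria for processes with interchangeable increments. *Z. Wahrsch. Verw. Gebiete* 27 (1973).

[14] G. Lawler and V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.

[15] R. Lyons and Y. Peres. *Probability on Trees and Networks.* Cambridge University Press, 2016.

[16] P. Michaeli, A. Nachmias and M. Shalev. The diameter of uniform spanning trees in high dimensions. *Probab. Theory Related Fields* 179 (2021).

[17] Y. Peres and D. Revelle. Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs. arXiv:math/0410430.

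[18] J. Schweinsberg. The loop-erased random walk and the uniform spanning tree on the four-dimensional discrete torus. *Probab. Theory Related Fields* 144 (2009).

[19] M. Wang. Stable trees as mixings of inhomogeneous continuum random trees. arXiv:2211.07253.

[20] D. B. Wilson. Generating random spanning trees more quickly than the cover time. *Proc. 28th ACM Symposium on Theory of Computing* (1996).
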